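\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}
\usepackage[left=25mm,right=25mm,top=38mm,bottom=34mm]{geometry}

\newcommand{\spa}{\medskip}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rmk}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\sE}{\mathcal E}
\newcommand{\sO}{\mathcal O}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\newcommand{\sY}{\mathcal Y}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Ch}{\check{\mathrm C}}
\newcommand{\Conn}{\mathbf{Conn}}
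\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Cpt}{Cpt}
\DeclareMathOperator{\HH}{HH}

\begin{document}

\title[The number of local systems]{On the number of local systems on a projective variety over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Lang--Weil estimate for local systems on smooth projective varieties of any dimension. On almost every reduction of a complex variety to a finite field $\F_q$, the number of Frobenius-invariant irreducible $\ell$-adic local systems, or convergent isocrystals, of a given rank is $cq^{D/2}+O(q^{(D-1)/2})$. Here $D$ is the dimension of the variety of irreducible complex local systems and $c$ is the number of its $D$-dimensional components preserved by Frobenius. The estimate comes from an exact mass formula.
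\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In this article we determine the order of magnitude of the number of local systems on a smooth projective variety over a finite field of large characteristic. If $X$ is smooth, projective and geometrically connected over $\F_q$, write $N(X,r)$ for the number of isomorphism classes of irreducible lisse $\overline{\Q}_\ell$-sheaves of rank $r$ on $X\otimes\overline{\F}_q$ which are fixed by Frobenius. By the theory of companions, this is also the number of irreducible $F$-invariant convergent isocrystals of rank $r$ (Section~\ref{ss:comp}). As the finite field grows, these isocrystals exhaust the simple objects of the category of $F$-able isocrystals. D'Addezio and Esnault \cite{DE} described how this category, and its counterpart in Hodge theory, are built from their simple objects. We ask how many simple objects there are.

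\spa For curves, $N(X,2)$ was computed by Drinfeld \cite{Dri}, and $N(X,r)$ by Yu \cite{Yu}, following conjectures of Deligne \cite{Del}. Both count automorphic forms, which are not available in higher dimension. There, $N(X,r)$ is finite by a theorem of Deligne \cite{EK}, and Esnault--Groechenig \cite{EG20} showed that rigid complex local systems give rise to $F$-isocrystals for almost all $p$. Recently Abe--Yu \cite{AY} expressed $N(X,r)$, for liftable $X$, as the trace of an operator on the $\ell$-adic cohomology of a rigid analytic moduli space; see also \cite{EG25} and \cite{OS}. The problem of understanding this operator is left open in \cite[\S1.2.1]{AY}, and to our knowledge the size of $N(X,r)$ was not known. Our main result says that it is governed by the complex character variety.

\spa Let $R\subseteq\C$ be a finitely generated ring and let $X$ be a smooth projective $R$-scheme with geometrically connected fibres. Let $D$ be the dimension of the variety of irreducible rank $r$ complex local systems on $X(\C)$ and let $I$ be the set of its irreducible components of dimension $D$. If this variety is empty, put $D=0$ and $I=\emptyset$.

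\begin{thm}[Theorem \ref{t:main}]\label{i:main}
There are a dense open subscheme $S\subseteq\Spec R$ and a constant $c_0$ with the following property. For every finite field $\F_q$ and every $s\in S(\F_q)$ there is a map $f_s:I\to I$ such that, for all $n\geq1$,
$$\Big|\,N(X_s\otimes\F_{q^n},r)-\#\Fix(f_s^n)\cdot q^{nD/2}\,\Big|\leq c_0\,q^{n(D-1)/2}.$$
\end{thm}

The map $f_s$ is induced by the Frobenius pull-back of connections. If $I\neq\emptyset$, the leading coefficient is positive for all sufficiently divisible $n$, and if $I$ has one element it is always $1$. For a curve of genus $g\geq2$ one finds the leading term $q^{(g-1)r^2+1}$ of the formulas of Drinfeld and Yu. For an abelian variety and $r=1$ one has $N(X_s,1)=\#X_s(\F_q)$, so the exponent of the error term is optimal. As in the theorem of Lang and Weil \cite{LW}, the constant does not depend on the finite field, and one gets a statement in which no lifting is mentioned.

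\begin{cor}[Corollary \ref{c:unif}]\label{i:unif}
Given $m,e,r\geq 1$, there is a constant $c_1$ with the following property. Let $X\subseteq\mathbb P^m_{\F_q}$ be a smooth geometrically connected closed subvariety of degree at most $e$, in characteristic larger than $c_1$. Then there are an integer $d\geq0$ and a periodic sequence of integers $0\leq a_n\leq c_1$ such that, for all $n\geq 1$,
$$\big|N(X\otimes\F_{q^n},r)-a_nq^{nd}\big|\leq c_1q^{n(d-1/2)}.$$
The $a_n$ are not all zero, unless all the numbers $N(X\otimes\F_{q^n},r)$ are.
\end{cor}

Theorem \ref{i:main} follows from an exact identity. For $s\in S(\F_q)$, the Frobenius pull-back is an analytic self-map $F$ of a bounded $p$-adic domain $U$ in the moduli space of rank $r$ flat bundles. Let $Y$ be an irreducible component of this moduli space whose general point is irreducible. Its dimension is even, say $2d$.

\begin{thm}[Theorem \ref{t:mass}]\label{i:mass}
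If $F$ maps $Y\cap U$ into $Y$, then
$$\sum_y m(y)=q^d,$$
where $y$ runs over the fixed points of $F$ on the normalisation of $Y\cap U$. The mass $m(y)$ is the trace of the inverse of $F^*$ on the completed local ring at $y$. At a smooth point it equals $\det(1-dF_y^{-1})^{-1}$.
\end{thm}

By the $p$-adic form of Weil II, every mass is $1+O(q^{-1/2})$ as a complex number, whence the count. Frenkel and Ng\^o \cite[\S6]{FN} proposed, for curves, to interpret sums of this kind over Langlands parameters as fixed point formulas in coherent cohomology. We carry this out $p$-adically, in any dimension.

\spa Let us describe the method. Up to the factor $q^d$, the sum in Theorem \ref{i:mass} is the trace of $F^*$ on the cohomology of the structure sheaf. Thus we have to show that this cohomology is essentially reduced to the constants. This is where Hodge theory enters. In Section~\ref{s:special} we degenerate $Y$ to a variety of Higgs bundles and prove the following.

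\begin{thm}[Proposition \ref{p:lag} and Theorem \ref{t:dR}]\label{i:dR}
The normalisation of $Y$ degenerates to a variety $\sY_0$ with rational Gorenstein singularities, on which the Hitchin map induces a Lagrangian fibration $\sY_0\to B$. The algebra $H^\bullet(\sY_0,\sO)$, with the Bockstein operator of the degeneration, is the de Rham complex of reflexive forms on $B$.
\end{thm}

The description of $H^\bullet(\sY_0,\sO)$ is a singular version of a theorem of Matsushita \cite{Mat}, from whom we borrow the use of Koll\'ar's theorems. That the passage from Higgs bundles to connections turns on a de Rham differential is familiar from the geometric Langlands programme, see \cite{Lau}, \cite{Ari} and \cite{FT}. As $B$ is a cone, its de Rham complex is a resolution of the constants. In Section~\ref{s:isoc} we transfer this to $U$. For this we take for $U$ the set of connections $\nabla$ such that $\sqrt p\,\nabla$ preserves a lattice. This domain is small enough for Frobenius to be defined on it, and large enough for the Poincar\'e lemma to survive. The fixed point formula we need, for singular and non-proper rigid spaces, is proved in Appendix~\ref{s:app}.

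\spa Two questions are not settled here. We prove nothing about the fibres outside $S$, and in particular about non-liftable varieties. We also do not show that $f_s$ is bijective, although we expect it to be.

\section{Notation}

\subsection{}
If $\Gm$ acts on a scheme, a function, form or cohomology class $\alpha$ has \emph{weight} $w$ if $t^*\alpha=t^w\alpha$. For a normal variety $B$, we write $\Omega^{[i]}_B$ for the reflexive hull of $\Omega^i_B$ and $K_B$ for the canonical sheaf. The coordinate of $\A^1$ is $\lambda$, and if $Y$ is a scheme over $\A^1$, then $Y_a$ is its fibre at $\lambda=a$.

\subsection{}\label{ss:hod}
Fix $r\geq1$. For a smooth connected complex projective variety $X$, let $M(X)\to\A^1$ be Simpson's moduli space of semistable rank $r$ bundles with integrable $\lambda$-connection and vanishing rational Chern classes (\cite{Sim94}, \cite{Sim97}). The fibre $M(X)_0$ parametrises polystable Higgs bundles. The fibre $M(X)_1$ parametrises semisimple flat bundles and is analytically isomorphic to the character variety. The group $\Gm$ acts by scaling the $\lambda$-connection, and identifies all the fibres over $\lambda\neq0$. Every harmonic bundle defines a holomorphic section of $M(X)\to\A^1$, called a \emph{preferred section}. These sections are compatible with pull-back and give a homeomorphism \cite[\S4]{Sim97}
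\begin{equation}\label{e:tw}
M(X)\simeq M(X)_0\times\C.
\end{equation}

\subsection{}\label{ss:curve}
Let $C$ be a smooth projective curve of genus at least $2$ and put $M:=M(C)$. The variety $M_1$ is normal, and so is the scheme of flat bundles with a frame at a point \cite[\S11]{Sim94}. The Hitchin map
$$h:M_0\to\bigoplus_{k=1}^rH^0(C,K_C^{\otimes k}),\qquad (E,\theta)\mapsto(\Tr\theta^k)_k,$$
is proper. A point of $M$ is a sum $\bigoplus E_i^{\oplus m_i}$ with the $E_i$ stable and distinct, and its \emph{type} is the unordered collection of the pairs $(\operatorname{rk}E_i,m_i)$. By Luna's slice theorem \cite{Luna}, the points of type $\tau$ form a locally closed \emph{stratum} $M^\tau$, smooth over $\A^1$. It is a finite \'etale quotient of an open subset of the fibre product of the moduli spaces of the $E_i$. It carries the relative symplectic form of weight $1$
$$\omega(a,b)=\sum_im_i\int_C\Tr(a_i\cup b_i),\qquad a_i,b_i\in H^1(C,\End E_i),$$
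where the cohomology is that of the $\lambda$-connection. The $L^2$-metric makes $M_0^\tau$ a hyperk\"ahler manifold. On $M^\tau$ the map \eqref{e:tw} is a diffeomorphism, which identifies $M^\tau$ with the part over $\A^1$ of the twistor space. On each fibre $\omega$ is proportional to the holomorphic symplectic form of the metric (\cite{Hit}, \cite[\S\S3--4]{Sim97}).

\subsection{}\label{ss:cover}
The space $M(X)$ is a good quotient of a scheme which carries a family of $\lambda$-connections. Good quotients are universal topological epimorphisms. Hence, by \cite[Thm.~3.1.9]{Voe}, there is a proper surjective morphism $M'\to M(X)$ which, Zariski locally on $M'$, is the classifying map of a family. We call it a \emph{cover with local families}.

\subsection{}\label{ss:comp}
Let $X$ be smooth, projective and geometrically connected over $\F_q$. Isocrystals have coefficients in $\overline{\Q}_p$, and $F$ is the $q$-power Frobenius. An isocrystal $E$ is \emph{$F$-invariant} if $F^*E\simeq E$. The irreducible $F$-invariant convergent isocrystals correspond to the $F$-isocrystals which stay irreducible over all finite extensions of $\F_q$, taken up to constant twists. The sheaves counted by $N(X,r)$ have the same description in terms of Weil sheaves. By \cite{Abe}, \cite{AE} and \cite{Ked20}, an isomorphism $\overline{\Q}_\ell\simeq\overline{\Q}_p$ gives a bijection between irreducible lisse Weil sheaves and irreducible $F$-isocrystals which preserves the characteristic polynomials of Frobenius at closed points. It commutes with constant twists and with extension of $\F_q$. Therefore $N(X,r)$ is the number of irreducible $F$-invariant convergent isocrystals of rank $r$. It is the latter number that we estimate.

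\section{Special subvarieties}\label{s:special}

In this section we work over $\C$, with $C$ and $M$ as in Section~\ref{ss:curve}. The following notion is an algebraic variant of Verbitsky's trianalytic subvarieties \cite{Ver}; see also \cite[\S3]{Sim97}.

\begin{defn}
A Zariski closed subset $W\subseteq M$ is \emph{special} if it is $\Gm$-stable and is a union of preferred sections. We give it the reduced structure. We write $W^\circ$ for the dense open set of points near which $W$ is non-singular and contained in a single stratum, and we put $\partial W:=W\setminus W^\circ$.
\end{defn}

The example we have in mind is the following.

\begin{lem}\label{l:WX}
Let $C\subseteq X$ be a smooth complete intersection of ample divisors. The restriction $M(X)\to M$ is finite and injective, and its image $W_X$ is special. A flat bundle on $X$ is irreducible if and only if its restriction to $C$ is.
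\end{lem}
\begin{proof}
The map $\pi_1(C)\to\pi_1(X)$ is surjective. This gives the last assertion and shows that the map of character varieties is a closed embedding. By \eqref{e:tw}, the map $M(X)\to M$ is a closed embedding for the classical topology, whose image is a union of preferred sections. In particular it is proper and injective. It is also $\Gm$-equivariant.
\end{proof}

\begin{lem}\label{l:special}
If $W$ is special, so are $\partial W$ and the irreducible components of $W$. If $Y$ is special and irreducible, then $Y^\circ\to\A^1$ is the twistor family of a connected hyperk\"ahler submanifold $Y^\circ_0$ of some $M_0^\tau$. In particular, the fibres of $Y$ have even dimension $2d$, those of $\partial Y$ have dimension at most $2d-2$, and $\omega$ is non-degenerate on the fibres of $Y^\circ$.
\end{lem}
\begin{proof}
Under \eqref{e:tw}, the set $W$ and the strata are products with $\C$. So is the set of points near which $W$ lies in a single stratum. On a stratum \eqref{e:tw} is a diffeomorphism, and an analytic subset of a complex manifold is non-singular exactly where it is a $C^\infty$-submanifold \cite[\S2]{Mil}. Hence $W^\circ=W^\circ_0\times\C$ with $W_0^\circ$ a submanifold. It follows that $\partial W$ and the closures of the connected components of $W^\circ$ are unions of preferred sections. They are Zariski closed and $\Gm$-stable, hence special.

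The manifold $Y_0^\circ$ is a complex submanifold for the complex structure of every fibre $M^\tau_a$. Its tangent spaces are therefore quaternionic subspaces, so it is hyperk\"ahler. The bound for $\partial Y$ holds because the fibres of its components have even dimension as well.
\end{proof}

\begin{lem}\label{l:ext}
Let $T$ be a smooth connected variety and let $g:T\to M$ be a morphism. Let $\omega$ be the form on the stratum which contains the image of the generic point. If $\lambda$ is constant on $T$, the rational form $g^*\omega$ is regular. Otherwise $g^*(\omega^d\wedge d\lambda)$ is regular for every $d$.
\end{lem}
\begin{proof}
Regularity can be checked after a smooth alteration, by taking traces. Thus by Section~\ref{ss:cover} we may assume that $g$ classifies a family $\sE$. Its Kodaira--Spencer class $\kappa$ lies in $H^1(C\times T,\End\sE\otimes\Omega^1_{T/\A^1})$, and $\int_C\Tr(\kappa\cup\kappa)$ is a regular section of $\Omega^2_{T/\A^1}$. It suffices to see that at the generic point this section is a non-zero constant times $g^*\omega$. Over a finite extension of the function field of $T$, the family has a filtration with geometrically stable quotients. The class $\kappa$ comes from the endomorphisms which preserve this filtration, and the claim follows from the additivity of the trace.
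\end{proof}

For the rest of the section, $Y$ is an irreducible special subvariety with fibres of dimension $2d$, and $\sY$ is its normalisation. We view $Y^\circ$ as an open subset of $\sY$.

\begin{prop}\label{p:sing}
The scheme-theoretic fibres $\sY_0$ and $\sY_1$ are irreducible and normal, with rational Gorenstein singularities. Their canonical sheaves are generated by $\omega^d$.
\end{prop}
\begin{proof}
The form $\omega^d\wedge d\lambda$ vanishes nowhere on $Y^\circ$, whose complement has codimension at least $2$. So it generates $K_{\sY}$. By Lemma \ref{l:ext} it is regular on a resolution. Thus $\sY$ has canonical singularities, which are rational by \cite{Elk}, and in particular $\sY$ is Cohen--Macaulay. The Cartier divisor $\sY_a$ is then Cohen--Macaulay. Outside a subset of codimension at least $2$ it is the connected manifold $Y_a^\circ$, so it is normal and irreducible. Now repeat the first argument for the form $\omega^d$ on $\sY_a$.
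\end{proof}

Functions which commute on a symplectic manifold need not commute on a symplectic submanifold. In our situation they do, for a reason of growth.

\begin{lem}\label{l:poisson}
The components of $h$ Poisson commute on $Y_0^\circ$. In particular, $\dim h(Y_0)\leq d$.
\end{lem}
\begin{proof}
Let $u$ and $v$ be the functions obtained by applying linear forms to $\Tr\theta^k$ and $\Tr\theta^l$. They have weights $k$ and $l$, and $\omega$ has weight $1$. So for $y=(E,\theta)\in Y_0^\circ$,
\begin{equation}\label{e:hom}
\{u,v\}(ty)=t^{k+l-1}\{u,v\}(y).
\end{equation}
Let $t\to+\infty$. The eigenvalues of $t\theta$ are $O(t)$. By Simpson's estimate, in the form of \cite[Prop.~2.1]{Moc}, the supremum norm of $t\theta$ for the harmonic metric of $(E,t\theta)$ is $O(t)$ as well. A unit tangent vector at $ty$ is represented by a harmonic pair $(a,b)$, where the variation $b$ of the Higgs field has $L^2$-norm $O(1)$. The value of $du$ on it is the integral of $k\Tr((t\theta)^{k-1}b)$ against a fixed smooth tensor on $C$. Hence $|du|=O(t^{k-1})$ at $ty$, and likewise $|dv|=O(t^{l-1})$. The Poisson tensor of the hyperk\"ahler manifold $Y^\circ_0$ has constant norm, so $\{u,v\}(ty)=O(t^{k+l-2})$. By \eqref{e:hom} this forces $\{u,v\}(y)=0$. The differentials of the components of $h$ thus span an isotropic subspace, which has dimension at most $d$.
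\end{proof}

Put $B:=\Spec H^0(\sY_0,\sO)$. It is a normal variety, finite over the target of $h$, and $\pi:\sY_0\to B$ is projective with connected fibres. The ring $\sO(B)$ is a domain, integral over a ring generated in positive weights. So its weights are non-negative and its part of weight $0$ is $\C$.

\begin{prop}\label{p:lag}
The variety $B$ has dimension $d$. The general fibre of $\pi$ is an abelian variety, contained in $Y_0^\circ$ and Lagrangian there.
\end{prop}
\begin{proof}
By Lemma \ref{l:ext}, $\omega$ extends to an equivariant resolution of $\sY_0$. Being closed of weight $1$, it is the differential of its contraction with the vector field of the $\Gm$-action. Regular $1$-forms on smooth projective varieties are closed, so $\omega$ vanishes on the general fibre of the resolution over $B$. This fibre meets $Y^\circ_0$, hence has dimension at most $d$. Together with Lemma \ref{l:poisson} this gives $\dim B=d$. The same lemma, applied to the components of $\partial Y$, gives $\dim h((\partial Y)_0)<d$. So the general fibre lies in $Y_0^\circ$ and is Lagrangian. The Hamiltonian vector fields of local coordinates on $B$ trivialise its tangent bundle, so it is an abelian variety.
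\end{proof}

Write $H^i:=H^i(\sY_0,\sO)$ and $H:=\bigoplus_iH^i$. Let $\delta:H^i\to H^{i+1}$ be the Bockstein operator of the sequence
$$0\to\sO_{\sY_0}\xrightarrow{\lambda}\sO_{\sY}/\lambda^2\to\sO_{\sY_0}\to0.$$
It is a graded derivation of square zero which lowers the weight by $1$.

\begin{thm}\label{t:dR}
The identity of $\sO(B)$ extends to an isomorphism of differential graded algebras
$$\big(\Gamma(B,\Omega_B^{[\bullet]}),d\big)\xrightarrow{\sim}(H,\delta).$$
Moreover, the weights of $H$ are non-negative.
\end{thm}
\begin{proof}
We identify sheaves on $B$ with their sections. We first show that the $H^i$ are reflexive. By Proposition \ref{p:sing}, $\sO_{\sY_0}$ is isomorphic to the derived direct image of the canonical sheaf of a resolution. By Koll\'ar's theorems (\cite[I, Thm.~2.1 and II, Thm.~3.1]{Kol}, applied to a compactification), the $H^i$ are torsion-free and $R\pi_*\sO\simeq\bigoplus H^i[-i]$. If $K_B^\bullet$ is the dualising complex, duality gives
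$$\bigoplus_i\RHom(H^i,K_B^\bullet)[i]\simeq R\pi_*K_{\sY_0}[2d].$$
The cohomology of $\RHom(H^i,K_B^\bullet)$ is $\Hom(H^i,K_B)$ in degree $-d$ and is torsion in the other degrees. The right-hand side has torsion-free cohomology, so $H^{d-i}\simeq\Hom(H^i,K_B)$ is reflexive. For $i=0$ the isomorphism
\begin{equation}\label{e:top}
H^d\cdot\omega^d=R^d\pi_*K_{\sY_0}\xrightarrow{\sim}K_B
\end{equation}
is dual to $\sO_B\to R\pi_*\sO$, so it is $\Gm$-equivariant.

\spa The derivation $\delta$ defines a morphism of differential graded algebras $\Omega_B^\bullet\to H$. It extends to an $\sO_B$-algebra morphism $\rho:\Omega_B^{[\bullet]}\to H$, which still commutes with the differentials because $H$ is torsion-free. In degree $i$ it lowers the weight by $i$.

We claim that $\rho$ is generically bijective. Let $\omega_I$ be the K\"ahler form of $Y_0^\circ$. Up to a non-zero constant, the Kodaira--Spencer class of a twistor family at $\lambda=0$ is the image of $\omega_I$ under the isomorphism $\Omega^1\simeq T$ given by $\omega$ \cite[\S3(F)]{HKLR}. So if $u\in\sO(B)$ has Hamiltonian vector field $\xi_u$, then $\delta u$ is represented, up to this constant, by the contraction of $\omega_I$ with $\xi_u$. On a general fibre $A$ of $\pi$ the $\xi_u$ span $H^0(A,T_A)$, and contraction with a K\"ahler class is an isomorphism $H^0(A,T_A)\to H^1(A,\sO)$. Since $H^\bullet(A,\sO)$ is the exterior algebra on $H^1(A,\sO)$, the claim follows from generic base change.

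\spa The composite of $\rho:K_B=\Omega_B^{[d]}\to H^d$, of the multiplication by $\omega^d$ and of \eqref{e:top} is a non-zero endomorphism of $K_B$ which preserves weights. It is given by a function of weight $0$, that is, by a constant. So $\rho$ is bijective in degree $d$. Now localise at a point of codimension $1$ of $B$, and view $\Omega_B^i$ as a submodule of full rank of $H^i$. The product of an element of $H^i$ with $\Omega_B^{d-i}$ lies in $H^d=\Omega^d_B$. As the wedge pairing is perfect, this element lies in $\Omega^i_B$. Thus $\rho$ is bijective in codimension $1$, and by reflexivity it is bijective.

\spa Finally, the action of $\Gm$ on $B$ extends to $\A^1\times B\to B$. As $\pi$ is proper, the action on $\sY_0$ extends to a morphism $\Gamma\to\sY_0$, for some resolution $\Gamma\to\A^1\times\sY_0$. The singularities being rational, $H^i(\Gamma,\sO)=H^i\otimes\C[t]$. So the coaction $H^i\to H^i\otimes\C[t^{\pm1}]$ takes values in $H^i\otimes\C[t]$.
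\end{proof}

\begin{cor}\label{c:eta}
Let $\nu$ be the operator which multiplies the part of weight $w$ of $H^i$ by $w+i$. Its kernel is $\C\cdot1$. There is an $\sO(B)$-linear operator $\eta:H^{\bullet+1}\to H^\bullet$, raising the weight by $1$, such that $\delta\eta+\eta\delta=\nu$.
\end{cor}
\begin{proof}
The first assertion holds because $w\geq0$. Under Theorem \ref{t:dR}, $\nu$ is the Lie derivative along the vector field of the $\Gm$-action on $B$. Take for $\eta$ the contraction with this field.
\end{proof}

\section{Isocrystals}\label{s:isoc}

\subsection{}\label{ss:model}
Let $R\subseteq\C$ and $X/R$ be as in the introduction. Multiplying $X$ by $\mathbb P^2$ changes neither side of Theorem \ref{i:main}. So after localising $R$ we may choose a smooth complete intersection curve $C\subseteq X$ of genus at least $2$. Let $\sS$ be a finite set of irreducible special subvarieties of $M$, defined over the algebraic closure of the fraction field of $R$. Localising further, we may assume that $R$ is smooth over $\Z[1/6]$ and that the following hold over a finite $R$-algebra $R'\subseteq\C$.
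\begin{itemize}
\item[a)] Let $M_{R'}$ be Langer's moduli scheme of semistable $\lambda$-connections of rank $r$ and degree $0$ on $C_{R'}$ \cite[Thm.~1.1]{Lan}. A cover of $M$ with local families on $C$ extends to a proper surjective cover of $M_{R'}$ with local families. Likewise, the closure of $W_X$ in $M_{R'}$ has a proper surjective cover with local families on $X$.
\item[b)] For $Y\in\sS$, the normalisation $\sY$ extends to a $\Gm$-scheme, finite over $M_{R'}$, on which $\lambda$ is not a zero-divisor. The map $h$ is proper on $\sY_0$.
\item[c)] Each $\sY$ has a finite cover by $\Gm$-stable affine open sets, such that the terms and the cohomology groups of the \v{C}ech complex of $\sO_{\sY_0}$ are free $R'$-modules. The operator $\eta$ is defined over $R'$.
\end{itemize}
For a) we use Section~\ref{ss:cover} and Lemma \ref{l:WX}. For c) we use generic freeness, and the fact that $\eta$ is a linear map between finitely generated $\sO(B)$-modules. Put $S:=\Spec R$.

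\subsection{}
Fix $s\in S(\F_q)$, of characteristic $p\geq5$. Lift it to a homomorphism $R\to W(\F_q)$ which sends a system of \'etale coordinates to algebraically independent elements. This lift is injective. We can therefore choose an isomorphism $\overline{\Q}_p\simeq\C$ compatible with the two embeddings of $R$, and we use it to identify the two fields. We write $|\cdot|_\C$ for the complex absolute value. Put
$$\varpi:=\sqrt p.$$
Since $p\geq5$, the numbers $\varpi^j/j!$ with $j\geq1$ have positive valuation and tend to $0$. The letter $K$ denotes a finite extension of $\Q_p$, enlarged when necessary, whose ring of integers $\sO_K$ contains $W(\F_q)$, $R'$ and $\varpi$.

\subsection{}\label{ss:frob}
Let $\Conn(X)$ be the category of flat bundles $(E,\nabla)$ on $X_K$, for variable $K$, which have a coherent lattice $\sE$ on $X_{\sO_K}$ stable under $\varpi\nabla$. It is closed under subquotients, tensor products and duals. It is also closed under extensions, as one sees by dividing the lattice of the subobject by a large power of $p$.

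The Frobenius pull-back is defined on this category by the usual recipe (compare \cite{Shi}). Choose local lifts $\varphi$ of Frobenius on the formal completion of $X_{W(\F_q)}$. Two lifts are congruent modulo $p$. In local coordinates $t$, the term of index $\alpha$ of the Taylor series
$$\varphi'^*e\longmapsto\sum_\alpha\frac{(\varphi'^*t-\varphi^*t)^\alpha}{\alpha!}\,\varphi^*(\nabla_\partial^\alpha e),\qquad e\in\sE,$$
is thus divisible by $\varpi^{|\alpha|}/\alpha!$. So the series converges and glues the $\varphi^*\sE$. The result is algebraic by GAGA, and we denote its generic fibre by $F^*E$. Since $d\varphi$ is divisible by $p$,
\begin{equation}\label{e:small}
\nabla(\varphi^*e)\in\varpi\cdot\varphi^*\sE\otimes\Omega^1.
\end{equation}
We obtain an exact $\otimes$-functor $F^*:\Conn(X)\to\Conn(X)$ which commutes with restriction to $C$.

The construction applies to families over $p$-adic formal schemes. It also applies to any analytic family, in a small neighbourhood of a member which belongs to $\Conn(C)$. Indeed, local bases in which the matrix of $\varpi\nabla$ is integral keep this property in such a neighbourhood.

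Convergent isocrystals on $X_s$ come from crystals, so they belong to $\Conn(X)$, and on them $F^*$ is the usual functor. Conversely, by \eqref{e:small} the lattice of $F^*E$ has a topologically quasi-nilpotent connection. So if $F^*E\simeq E$, then $E$ underlies an $F$-crystal up to isogeny, and it is convergent \cite[Thm.~2.4.2]{Ber}.

\begin{lem}\label{l:desc}
Let $E\in\Conn(C)$.
\begin{itemize}
\item[1)] The functor $F^*$ is a bijection from the subobjects of $E$ to those of $F^*E$. In particular, it is fully faithful and preserves irreducibility.
\item[2)] For $a\in\Ext^1(\sO,E)$ and $b\in\Ext^1(E,\sO)$ one has $\int_CF^*b\cup F^*a=q\int_Cb\cup a$.
\end{itemize}
\end{lem}
\begin{proof}
1) This is Frobenius descent, and we recall the classical argument. Locally choose an invertible coordinate $t$ and the lift with $\varphi^*t=t^q$. On generic fibres $\varphi$ is a Galois cover with group $\mu_q$. Put $\vartheta:=\nabla_{t\partial_t}$. Since $\vartheta(\varphi^*e)=q\,\varphi^*(\vartheta e)$, we have an identity of power series in $x$
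$$\sum_nx^n\binom{\vartheta}{n}\varphi^*e=\sum_n\big((1+x)^q-1\big)^n\varphi^*\binom{\vartheta}{n}e.$$
Let $\zeta$ be a primitive $q$-th root of unity. On the disc $|x|\leq|\zeta-1|$ one has $|(1+x)^q-1|\leq|p|$, so the series converge there. At $x=\zeta-1$, the operator on the left fixes the sections $\varphi^*e$ and acts on functions through $t\mapsto\zeta t$. So it is the Galois action of $\zeta$. Every subobject of $\varphi^*E$ is stable under this operator, hence descends uniquely to a subobject of $E$. By uniqueness these subobjects glue. Full faithfulness follows by considering graphs.

\spa 2) For $E=\sO$ this is the action of Frobenius on $H^2_{\rm crys}(C_s)$. Next, $b\cup a=0$ if and only if $a$ lifts to an extension of $\sO$ by the middle term of $b$. This property is preserved by the exact functor $F^*$. In general, as $C$ has positive genus, there are $a_0,b_0\in\Ext^1(\sO,\sO)$ with $b_0\cup a_0=-b\cup a$. Apply the second case to the classes $(a,a_0)$ and $(b,b_0)$ for $E\oplus\sO$, and the first case to $a_0$ and $b_0$.
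\end{proof}

Let $U$ be the rigid generic fibre of the formal completion of the fibre of $M_{\sO_K}$ at $\lambda=\varpi$. Using the $\Gm$-action, we view $U$ as a quasi-compact open subspace of $M_1^{\rm an}$. Its special fibre is a moduli space of Higgs bundles. For a special subset $W$ we abbreviate $W_1^{\rm an}\cap U$ to $W\cap U$.

\begin{prop}\label{p:F}
The points of $U$ are the semisimple objects of rank $r$ of $\Conn(C)$. The functor $F^*$ defines a morphism $F:U\to U$ with the following properties.
\begin{itemize}
\item[1)] It is injective on points and preserves types, and $F^*\omega=q\omega$ on each stratum.
\item[2)] Every point of $F(U)$ specialises to a point of $h^{-1}(0)$.
\item[3)] It maps $W_X\cap U$ into itself. The stable fixed points of $F$ in $W_X\cap U$ are in bijection with the irreducible $F$-invariant convergent isocrystals of rank $r$ on $X_s$.
\end{itemize}
\end{prop}
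\begin{proof}
A point of $U$ lifts to an $\sO_K$-point of the cover in Section~\ref{ss:model}.a), which provides a lattice. Conversely, by Langton's theorem \cite[\S5]{Lan}, a lattice stable under $\varpi\nabla$ can be replaced by one with semistable reduction. This gives a point of $U$.

Let $U'\to U$ be the reduced generic fibre of the cover. Applying $F^*$ to the local families, we get locally on $U'$ morphisms to $M_1^{\rm an}$. As $F^*$ is exact, the value at a point depends only on its image in $U$. So these morphisms glue. The image of $U'$ in $U\times M_1^{\rm an}$ is a closed analytic subset, proper and bijective over $U$. Since $U$ is normal and $K$ has characteristic $0$, it is the graph of a morphism $F$, whose values lie in $U$.

\spa Part 1) follows from Lemma \ref{l:desc}, whose second part is applied to the $\End E_i$. By \eqref{e:small}, $F^*E$ has a lattice on whose reduction the Higgs field $\varpi\nabla$ vanishes. The characteristic polynomial of this Higgs field does not depend on the lattice, whence 2).

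\spa By Section~\ref{ss:model}.a), a point of $W_X\cap U$ is the class of $E|_C$ for some $E\in\Conn(X)$. Its image is the class of $(F^*E)|_C$, which lies in $W_X$. Suppose that the point is stable and fixed. Restriction to $C$ is fully faithful, so $F^*E\simeq E$, and $E$ is convergent. Conversely, by Lemma \ref{l:WX}, an irreducible $F$-invariant convergent isocrystal restricts to a stable fixed point, which determines it.
\end{proof}

A form of the next lemma is proved by Abe--Yu \cite[\S7.3]{AY}.

\begin{lem}\label{l:wt}
Let $y\in U$ be a fixed point of $F$. Every eigenvalue $\alpha$ of $F^*$ on $\fm_y/\fm_y^2$ satisfies $|\alpha|_\C=q^{j/2}$ for some integer $j\geq1$.
\end{lem}
\begin{proof}
Let $E$ be the semisimple convergent isocrystal on $C_s$ corresponding to $y$. We may replace $q$ by a power. So we may assume that $C$ has a point $x$ over $W(\F_q)$ and that each irreducible summand of $E$ has a Frobenius structure with determinant of finite order. Then $E$ is pure of weight $0$ by \cite{Abe}. By \cite{Ked06} and duality, the eigenvalues of Frobenius on $H^1(C,\End E)$ have absolute value $q^{1/2}$.

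Let $Q$ be the scheme of flat bundles with a frame at $x$, so that $M_1$ is the quotient of $Q$ by ${\rm GL}_r$. Let $z\in Q$ be $E$ with some frame, and let $O$ be its orbit. The fibre at $x$ is unchanged by $F^*$, so $F^*$ defines a morphism from a neighbourhood of $z$ to $Q^{\rm an}$. Compose it with the element of ${\rm GL}_r$ given by the Frobenius structure on $E_x$. We get a morphism which lifts $F$, fixes $z$ and preserves $O$. It acts by Frobenius on the outer terms of the sequence
$$0\to T_zO=\End(E_x)/\End(E)\to T_zQ\to H^1(C,\End E)\to0.$$
Hence $\widehat\sO_{Q,z}$ is the product, over $j\geq0$, of the parts where the eigenvalues have absolute value $q^{j/2}$. The part with $j=0$ is a quotient of a power series ring in $\dim O$ variables, and it surjects onto $\widehat\sO_{O,z}$. So it is isomorphic to $\widehat\sO_{O,z}$, and the ideal of $O$ is the part with $j\geq1$.

The map $\widehat\sO_{M_1,y}\to\widehat\sO_{Q,z}$ sends $\fm_y$ into this ideal, and it is injective by Luna's theorem. By Chevalley's lemma, the preimage of some power of $\fm_z$ is contained in $\fm_y^2$. Thus $\fm_y/\fm_y^2$ is a subquotient of the part with $j\geq1$ of an Artinian quotient of $\widehat\sO_{Q,z}$.
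\end{proof}

For $Y\in\sS$, let $\sU\subseteq\sY_1^{\rm an}$ be the preimage of $U$. It is the normalisation of $Y\cap U$. By Section~\ref{ss:model}.b), it is also the generic fibre of the formal completion of the fibre of $\sY_{\sO_K}$ at $\lambda=\varpi$. We write $\overline H{}^i$ for the quotient of the space of \v{C}ech cocycles by the closure of the space of coboundaries.

\begin{thm}\label{t:acyc}
One has $H^0(\sU,\sO)=K$ and $\overline H{}^i(\sU,\sO)=0$ for $i>0$. In particular, $Y\cap U$ is non-empty and irreducible.
\end{thm}
\begin{proof}
We base change everything to $\sO_K$. Let $\Ch$ be the \v{C}ech complex of $\sO_{\sY}$ for the cover in Section~\ref{ss:model}.c), let $\Ch_0:=\Ch/\lambda$, and let $H$ now denote the cohomology of $\Ch_0$. The weight spaces of $\Ch_0$ and of $H$ are projective, hence free, $\sO_K$-modules. Choose in each degree a linear section of $\Ch\to\Ch_0$ which preserves weights. This identifies the $\lambda$-adic completion of $\Ch$ with $\Ch_0[[\lambda]]$, with a differential $\sum_{j\geq0}\lambda^j\partial_j$ in which $\partial_j$ lowers the weight by $j$.

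As $\sO_K$ is principal, $(\Ch_0,\partial_0)$ is the direct sum of $H$ and of a contractible complex, compatibly with weights. By the homological perturbation lemma, $\Ch_0[[\lambda]]$ is homotopy equivalent to $H[[\lambda]]$ with a differential
$$\Delta=\lambda\delta+\lambda^2\delta_2+\lambda^3\delta_3+\cdots,$$
where $\delta_j$ lowers the weight by $j$. All the maps and homotopies involved are power series in $\lambda$ whose coefficients are $\sO_K$-linear. So we may complete $p$-adically and put $\lambda=\varpi$. We find that the \v{C}ech complex of $\sO_{\sU}$ is homotopy equivalent, as a complex of Banach spaces, to $(\widehat H[1/p],\Delta(\varpi))$.

\spa We now remove the higher terms of $\Delta$. By Corollary \ref{c:eta},
$$\Theta:=\lambda^{-1}(\Delta\eta+\eta\Delta)=\nu+\sum_{j\geq1}\lambda^j\Theta_j,$$
where $\Theta_j$ preserves the degree and lowers the weight by $j$. The operator $\Theta$ commutes with $\Delta$. Define $g=\sum_{j\geq0}\lambda^jg_j$ by
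$$g_0=1,\qquad jg_j=\sum_{i=1}^j\Theta_ig_{j-i}.$$
Then $g_j$ lowers the weight by $j$, so $\nu g_j-g_j\nu=-jg_j$, and the recursion says that $\Theta g=g\nu$. Therefore $g^{-1}\Delta g$ commutes with $\nu$. Its coefficient of $\lambda^j$ raises the degree by $1$ and lowers the weight by $j$, so it shifts the eigenvalues of $\nu$ by $1-j$. It must vanish for $j\neq1$. Hence
$$g^{-1}\Delta g=\lambda\delta.$$
By induction $j!\,g_j$ preserves $H$. So $g(\varpi)$ converges to an operator on $\widehat H$ which is congruent to the identity modulo the maximal ideal, hence is an automorphism. Thus our complex is isomorphic to $(\widehat H[1/p],\varpi\delta)$.

\spa This complex is the completed direct sum of the eigenspaces of $\nu$, which are subcomplexes. By Corollary \ref{c:eta}, the kernel of $\nu$ is $K\cdot1$ and the other eigenspaces are exact. Every cocycle is the limit of its truncations, which gives the first assertion. Finally, $\sU$ is normal and connected, hence irreducible.
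\end{proof}

\section{Fixed points}

We keep the notation of Section~\ref{s:isoc}. Let $e_0$ bound the embedding dimensions of the local rings of the varieties $\sY_1$, for $Y\in\sS$. Inverting finitely many primes in $R$, we assume that $(1-p^{-1/2})^{-e_0}\leq3/2$. The constants implied in $O(\cdot)$ are independent of $s$ and $q$.

\begin{thm}\label{t:mass}
Let $Y\in\sS$ have fibres of dimension $2d$, and suppose that $F$ maps $Y\cap U$ into itself. Then $F$ lifts to $\sU$ and has finitely many fixed points there. At a fixed point $y$, the ring $\widehat\sO_{\sU,y}$ is the completion of a graded algebra $\bigoplus_{j\geq0}A_j$, where the eigenvalues of $F^*$ on $A_j$ have absolute value $q^{j/2}$. The series
$$m(y):=\sum_{j\geq0}\Tr\big((F^*)^{-1}\,|\,A_j\big)$$
converges in $\C$, and
$$\sum_ym(y)=q^d.$$
The number of fixed points of $F$ on $\sU$ is $q^d+O(q^{d-1/2})$.
\end{thm}
\begin{proof}
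As $F$ is injective, it does not map the irreducible space $Y\cap U$ into $\partial Y$. So it lifts to the normalisation. Let us check that the lift is compact in the sense of Section~\ref{ss:cpt}. Embed the model of $\sU$ as an open subscheme of a projective $\sO_K$-scheme. The subset $h^{-1}(0)$ of its special fibre is proper, so it stays closed, and its tube is an open subset of the Berkovich space of $\sY_1$ contained in $\sU$. The complement of the tube in $\sU$ is a quasi-compact open subspace. By Proposition \ref{p:F}.2), its preimage under $F$ has no classical point, so it is empty. Thus $F(\sU)$ is a compact subset of the tube, and it can be covered by finitely many affinoids $V_i'\Subset V_i\subseteq\sU$.

\spa Let $y\in\sU$ be a fixed point, with image $\bar y\in U$. Write $\Phi$ for the action of $F^*$ on local rings. By Lemma \ref{l:wt}, $\Phi$ is an automorphism of $\widehat\sO_{M_1,\bar y}$. This ring is the completion of a finitely generated graded algebra, equal to $K$ in degree $0$, whose part of degree $j$ is the sum of the generalised eigenspaces for the eigenvalues of absolute value $q^{j/2}$. The same holds for its image in $\widehat\sO_{\sU,y}$, and we let $A'$ be the corresponding graded domain. Its normalisation $A$ is graded, with $A_0=K$, and the completion of $A$ is $\widehat\sO_{\sU,y}$. The conductor of $A$ in $A'$ contains an eigenvector of $\Phi$. Multiplying by it, we see that the eigenvalues on $A_j$ have absolute value $q^{j/2}$.

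In particular $1$ is not an eigenvalue on $\fm_y/\fm_y^2$, and Proposition \ref{p:trace} applies. The fixed points are finite in number. By Theorem \ref{t:acyc} and Lemma \ref{l:str}, the constants of Proposition \ref{p:trace} satisfy
\begin{equation}\label{e:one}
\sum_yc_y=T(\sO,{\rm id})=1.
\end{equation}

\spa We now compute $c_y$. Choose $V=A_1\oplus\dots\oplus A_k$ generating $A$, and put $\Sigma:=\Sym V$. For a finitely generated graded $\Sigma$-module $L$ with a compatible action of $\Phi$, put
$$P_L(\Phi):=\sum_i(-1)^i\Tr\big(\Phi\,|\,\Tor_i^\Sigma(L,K)\big).$$
By Corollary \ref{c:local}, $c_y=P_A(\Phi)/\det(1-\Phi|V)$. By Proposition \ref{p:sing}, $A$ is Cohen--Macaulay of dimension $2d$. So its canonical module satisfies
$$K_A\simeq\RHom_\Sigma(A,\Sigma\otimes\det V)[\dim V-2d],$$
and therefore $P_{K_A}(\Phi)=(-1)^{\dim V}\det(\Phi|V)\,P_A(\Phi^{-1})$. On the other hand $K_A=A\cdot\omega^d$, and $\Phi(\omega^d)=q^d\omega^d$ by Proposition \ref{p:F}.1). So $P_{K_A}(\Phi)=q^dP_A(\Phi)$. Comparing the two expressions, we find
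$$q^dc_y=\frac{P_A(\Phi^{-1})}{\det(1-\Phi^{-1}|V)}.$$
The right-hand side is the value at $t=1$ of the rational function $\sum_j\Tr(\Phi^{-1}|A_j)t^j$. This series converges for $|t|_\C<q^{1/2}$. Hence $q^dc_y=m(y)$, and \eqref{e:one} is the mass formula.

\spa Finally, $A$ is generated by at most $e_0$ homogeneous elements of positive degree. So
$$|m(y)-1|_\C\leq\sum_{j\geq1}q^{-j/2}\dim A_j\leq\varepsilon:=(1-q^{-1/2})^{-e_0}-1.$$
If $N$ is the number of fixed points, then $|N-q^d|\leq\varepsilon N$. As $\varepsilon\leq1/2$, we get $N\leq2q^d$ and $|N-q^d|\leq2\varepsilon q^d=O(q^{d-1/2})$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{t:main}
Let $X/R$, $D$ and $I$ be as in the introduction. There are a dense open subscheme $S\subseteq\Spec R$ and a constant $c_0$ such that for every $s\in S(\F_q)$ there is a map $f_s:I\to I$ satisfying, for all $n\geq1$,
$$\Big|\,N(X_s\otimes\F_{q^n},r)-\#\Fix(f_s^n)\cdot q^{nD/2}\,\Big|\leq c_0\,q^{n(D-1)/2}.$$
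If $I=\emptyset$, then $N(X_s\otimes\F_{q^n},r)=0$.
\end{thm}
\begin{proof}
Let $Z$ be the union of the irreducible components of $W_X$ which contain a stable point. By Lemma \ref{l:WX}, $I$ is in bijection with the set of components of $Z$ whose fibres have the maximal dimension $D$. Put $Z^{(0)}:=Z$ and $Z^{(j+1)}:=\partial Z^{(j)}$, and let $\sS$ be the set of irreducible components of all the $Z^{(j)}$. By Lemma \ref{l:special} this is a finite set of special subvarieties. They are defined by algebraic conditions, hence over the algebraic closure of the fraction field of $R$. We choose $S$ accordingly. By Section~\ref{ss:comp} and Proposition \ref{p:F}.3), $N(X_s,r)$ is the number of stable fixed points of $F$ in $Z\cap U$. This settles the case $I=\emptyset$.

\spa The morphism $F$ preserves $W_X$ and stability, and the stable points are Zariski dense in $Z\cap U$. So $F$ maps $Z\cap U$ into itself. For $Y\in I$, the space $Y\cap U$ is irreducible by Theorem \ref{t:acyc}, so its image lies in a component of $Z$. As $F$ is injective, this component is unique and belongs to $I$. We call it $f_s(Y)$. Passing from $\F_q$ to $\F_{q^n}$, with the same lift of $s$, replaces $F$ and $f_s$ by their $n$-th iterates. Since all constants are uniform, it is enough to treat $n=1$.

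\spa Let $y\in Z\cap U$ be a fixed point. By Lemma \ref{l:wt}, $F$ is an isomorphism near $y$. An automorphism of a noetherian ring which maps an ideal into itself maps it onto itself, so $F$ induces an automorphism of the germ of $Z_1$ at $y$. It preserves types, hence also the germs of all the $Z_1^{(j)}$. Choose $j$ with $y\in Z^{(j)}\setminus Z^{(j+1)}$. Then $y$ lies on a unique component $Y$ of $Z^{(j)}$, and it is a smooth point of $Y_1$. The morphism $F$ maps a neighbourhood of $y$ in $Y\cap U$ into $Y\cap U$. By irreducibility it maps all of $Y\cap U$ into itself. So $y$ is one of the fixed points counted in Theorem \ref{t:mass} for $Y$.

\spa The members of $\sS\setminus I$ have fibres of dimension at most $D-2$. By Theorem \ref{t:mass}, they account for $O(q^{D/2-1})$ fixed points. These include all the fixed points in $Z^{(1)}$, and in particular all those which are not stable. The other fixed points lie in $Y\setminus Z^{(1)}$ for a unique $Y\in I$, and $f_s(Y)=Y$. For each $Y$ with $f_s(Y)=Y$, the map $\sU\to Y\cap U$ is an isomorphism outside $Z^{(1)}$ and has fibres of bounded cardinality. By Theorem \ref{t:mass} again, $Y\setminus Z^{(1)}$ contains $q^{D/2}+O(q^{(D-1)/2})$ fixed points. It remains to sum over these $Y$.
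\end{proof}

\begin{cor}\label{c:unif}
Given $m,e,r\geq 1$, there is a constant $c_1$ with the following property. For every smooth geometrically connected closed subvariety $X\subseteq\mathbb P^m_{\F_q}$ of degree at most $e$, in characteristic larger than $c_1$, there are an integer $d\geq0$ and a periodic sequence of integers $0\leq a_n\leq c_1$ such that, for all $n\geq 1$,
$$\big|N(X\otimes\F_{q^n},r)-a_nq^{nd}\big|\leq c_1q^{n(d-1/2)}.$$
The $a_n$ are not all zero, unless all the numbers $N(X\otimes\F_{q^n},r)$ are.
\end{cor}
\begin{proof}
These subvarieties are parametrised by an open subscheme of the Hilbert scheme which is of finite type over $\Z$. By noetherian induction, it is a finite union of integral affine subschemes each of which either has positive characteristic, or has characteristic $0$ and satisfies the conclusion of Theorem \ref{t:main} at all its points over finite fields. A large $c_1$ excludes those of the first kind. Take $d=D/2$ and $a_n=\#\Fix(f_s^n)$. A self-map of a non-empty finite set has a periodic point, which gives the last assertion.
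\end{proof}

\appendix
\section{A coherent trace formula}\label{s:app}

\subsection{}\label{ss:cpt}
We prove here a Woods Hole formula for compact self-maps of possibly singular rigid spaces. The use of Hochschild homology for such formulas is well known for smooth proper varieties, see \cite{Lunts} and \cite{KP}. The local terms have the same shape as in \cite{BFQ}.

Let $Y$ be a quasi-projective variety over a finite extension $K$ of $\Q_p$, and let $U\subseteq Y^{\rm an}$ be a quasi-compact open subspace. We say that a morphism $F:U\to U$ is \emph{compact} if there are finitely many affinoid open subspaces $V_i'\Subset V_i$ of $U$ such that the $V_i'$ cover $F(U)$.

We use the theory of compact operators of \cite{Ser}. Banach spaces over $K$ are projective, so a continuous quasi-isomorphism between bounded complexes of Banach spaces is a homotopy equivalence. A compact endomorphism of such a complex has a supertrace $\Str$.

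\begin{lem}\label{l:str}
Let $u$ be a compact endomorphism of a bounded complex $L$ of Banach spaces. If the spaces $\overline H{}^i(L)$ are finite-dimensional, then $\Str(u)=\sum_i(-1)^i\Tr(u\,|\,\overline H{}^i(L))$.
\end{lem}
\begin{proof}
Let $\alpha\neq0$ lie in a finite extension of $K$. After extending scalars, $L$ is the topological direct sum of a finite-dimensional complex $L_\alpha$, on which $u-\alpha$ is nilpotent, and of a complex on which $u-\alpha$ is invertible. Thus $H^i(L_\alpha)$ is the generalised $\alpha$-eigenspace of $\overline H{}^i(L)$. The trace of a compact operator is the sum of its eigenvalues, so $\Str(u)=\sum_\alpha\alpha\,\chi(L_\alpha)$.
\end{proof}

\subsection{}
Let $F$ be compact. Let $\mathfrak U$ be a finite affinoid cover of $U$ which includes the $V_i$, and put $\mathfrak V':=\{V_i'\}$. Let $\mathfrak W$ be a finite affinoid cover of $U$ refining both $\mathfrak U$ and $F^{-1}\mathfrak V'$. We write $\mathbf A$ for the dg category of bounded complexes of vector bundles on $Y$, with the naive complexes of morphisms. Consider the $\mathbf A$-bimodule
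$$\mathcal M(P,Q):=\Ch\big(\mathfrak W,\mathcal Hom(F^*P,Q)\big).$$
The restriction $\Ch(\mathfrak U,P)\to\Ch(\mathfrak V',P)$ is compact. Composing it with the pull-back by $F$ and with the cup product, we get the first of the two morphisms of bimodules
\begin{equation}\label{e:zig}
\mathcal M(P,Q)\to\Cpt\big(\Ch(\mathfrak U,P),\Ch(\mathfrak W,Q)\big)\leftarrow\Cpt\big(\Ch(\mathfrak U,P),\Ch(\mathfrak U,Q)\big).
\end{equation}
Here $\Cpt$ is the complex of compact maps. The second morphism is induced by the refinement map. This is a homotopy equivalence, so the second morphism is a quasi-isomorphism. The supertrace vanishes on graded commutators. Hence \eqref{e:zig} gives a linear form on Hochschild homology
$$T:\HH_0(\mathbf A,\mathcal M)\to K.$$
A morphism $u:F^*P\to P$ in the derived category of $U$ is an element of $H^0(\mathcal M(P,P))$, and we write $T(P,u)$ for the value of $T$ on its class. By construction, $T(P,u)$ is the supertrace of a compact endomorphism of $\Ch(\mathfrak U,P)$ which induces $u\circ F^*$ on cohomology.

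\begin{prop}\label{p:trace}
Suppose that at every fixed point $y$ of $F$ over $\overline K$, the operator $F^*$ on $\fm_y/\fm_y^2$ does not have the eigenvalue $1$. Then there are finitely many fixed points. If they are $K$-rational, there are constants $c_y\in K$ such that, for all $(P,u)$,
$$T(P,u)=\sum_yc_y\Str\big(u\,|\,P\otimes k(y)\big).$$
\end{prop}
\begin{proof}
By the hypothesis, the fixed locus $\Fix(F)$ is reduced of dimension $0$. It is finite since $U$ is quasi-compact. It suffices to identify $\HH_0(\mathbf A,\mathcal M)$ with $\sO(\Fix(F))$, in such a way that the class of $u$ is the function $y\mapsto\Str(u\,|\,P\otimes k(y))$.

Let $\mathcal B$ be the Hochschild complex of $\mathbf A$ with coefficients in $(P,Q)\mapsto P^\vee\boxtimes Q$. It is a complex of sheaves on $Y\times Y$, and an increasing union of complexes built from finitely many direct sums of bounded complexes of vector bundles. So it can be used to compute derived pull-backs. Evaluation gives a map from $\mathcal B$ to the structure sheaf $\sO_{\rm diag}$ of the diagonal. We claim that it is a quasi-isomorphism. Let $Y',Y''\subseteq Y$ be affine open sets, where $Y''$ is the non-vanishing locus of a section of a line bundle $\mathcal L$. The sections of $\mathcal B$ on $Y'\times Y''$ form the derived tensor product over $\mathbf A$ of $P\mapsto\Gamma(Y',P^\vee)$ and of
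$$Q\mapsto\Gamma(Y'',Q)=\varinjlim_n\Hom(\mathcal L^{-n},Q).$$
The latter is a filtered colimit of representable modules. So the tensor product is $\varinjlim_n\Gamma(Y',\mathcal L^n)=\sO(Y'\cap Y'')$, as claimed.

Let $\gamma:=(F,{\rm id}):U\to Y\times Y$. The Hochschild complex of $\mathcal M$ is $\Ch(\mathfrak W,\gamma^*\mathcal B)$. The cohomology sheaves of $\gamma^*\mathcal B\simeq L\gamma^*\sO_{\rm diag}$ are coherent, lie in degrees $\leq0$, and are supported on the finite set $\Fix(F)$. Therefore $\HH_0(\mathbf A,\mathcal M)=H^0(U,\gamma^*\sO_{\rm diag})=\sO(\Fix(F))$. Under this identification, evaluation sends $u$ to its fibrewise supertrace.
\end{proof}

\begin{cor}\label{c:local}
In the situation of Proposition \ref{p:trace}, let $V$ be a finite-dimensional $F^*$-stable subspace which generates the maximal ideal of $\widehat\sO_{Y,y}$. Let $\mathcal K:=\widehat\sO_{Y,y}\otimes\wedge^\bullet V$ be its Koszul complex. Then
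$$c_y\det(1-F^*|V)=\sum_i(-1)^i\Tr\big(F^*\,|\,H_i(\mathcal K)\big).$$
\end{cor}
\begin{proof}
The perfect complex $\mathcal K$ has homology of finite length. By \cite[Thm.~2.6.3]{TT}, it is the completion of an object $P\in\mathbf A$ which is exact outside $y$. Morphisms $F^*P\to P$ in the derived category can be computed over $\widehat\sO_{Y,y}$, so the action of $F^*$ on $\mathcal K$ defines such a morphism $u$. Its supertrace on the fibre is $\det(1-F^*|V)$ at $y$ and $0$ at the other fixed points. By Lemma \ref{l:str}, $T(P,u)$ is the right-hand side of the formula.
\end{proof}

\begin{thebibliography}{HKLR87}

\bibitem[Abe18]{Abe} T. Abe, \emph{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. \textbf{31} (2018), 921--1057.

\bibitem[AE19]{AE} T. Abe and H. Esnault, \emph{A Lefschetz theorem for overconvergent isocrystals with Frobenius structure}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{52} (2019), 1243--1264.

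\bibitem[AY26]{AY} T. Abe and H. Yu, \emph{A Lefschetz fixed-point formula for moduli of isocrystals}, arXiv:2612.37293.

\bibitem[Ari01]{Ari} D. Arinkin, \emph{Orthogonality of natural sheaves on moduli stacks of $SL(2)$-bundles with connections on $\mathbb P^1$ minus $4$ points}, Selecta Math. \textbf{7} (2001), 213--239.

\bibitem[BFQ79]{BFQ} P. Baum, W. Fulton and G. Quart, \emph{Lefschetz--Riemann--Roch for singular varieties}, Acta Math. \textbf{143} (1979), 193--211.

\bibitem[Ber96]{Ber} P. Berthelot, \emph{Cohomologie rigide et cohomologie rigide \`a supports propres}, Pr\'epublication IRMAR 96-03, 1996.

\bibitem[DE20]{DE} M. D'Addezio and H. Esnault, \emph{On the universal extensions in Tannakian categories}, arXiv preprint, September 2020.

\bibitem[Del15]{Del} P. Deligne, \emph{Comptage de faisceaux $l$-adiques}, Ast\'erisque \textbf{369} (2015), 285--312.

\bibitem[Dri81]{Dri} V. Drinfeld, \emph{The number of two-dimensional irreducible representations of the fundamental group of a curve over a finite field}, Funct. Anal. Appl. \textbf{15} (1981), 294--295.

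\bibitem[Elk81]{Elk} R. Elkik, \emph{Rationalit\'e des singularit\'es canoniques}, Invent. Math. \textbf{64} (1981), 1--6.

\bibitem[EG20]{EG20} H. Esnault and M. Groechenig, \emph{Rigid connections and $F$-isocrystals}, Acta Math. \textbf{225} (2020), 103--158.

\bibitem[EG23]{EG25} H. Esnault and M. Groechenig, \emph{Cristallinity of rigid flat connections revisited}, arXiv:2309.15949.

\bibitem[EK12]{EK} H. Esnault and M. Kerz, \emph{A finiteness theorem for Galois representations of function fields over finite fields (after Deligne)}, Acta Math. Vietnam. \textbf{37} (2012), 531--562.

\bibitem[FN11]{FN} E. Frenkel and B. C. Ng\^o, \emph{Geometrization of trace formulas}, Bull. Math. Sci. \textbf{1} (2011), 129--199.

\bibitem[FT13]{FT} E. Frenkel and C. Teleman, \emph{Geometric Langlands correspondence near opers}, J. Ramanujan Math. Soc. \textbf{28A} (2013), 123--147.

\bibitem[Hit87]{Hit} N. Hitchin, \emph{The self-duality equations on a Riemann surface}, Proc. London Math. Soc. \textbf{55} (1987), 59--126.

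\bibitem[HKLR87]{HKLR} N. Hitchin, A. Karlhede, U. Lindstr\"om and M. Ro\v{c}ek, \emph{Hyperk\"ahler metrics and supersymmetry}, Comm. Math. Phys. \textbf{108} (1987), 535--589.

\bibitem[Ked06]{Ked06} K. Kedlaya, \emph{Fourier transforms and $p$-adic `Weil II'}, Compos. Math. \textbf{142} (2006), 1426--1450.

\bibitem[Ked20]{Ked20} K. Kedlaya, \emph{\'Etale and crystalline companions, II}, arXiv:2008.13053.

\bibitem[Kol86]{Kol} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves I, II}, Ann. of Math. \textbf{123} (1986), 11--42, and \textbf{124} (1986), 171--202.

\bibitem[KP16]{KP} G. Kondyrev and A. Prikhodko, \emph{Categorical proof of holomorphic Atiyah--Bott formula}, arXiv:1607.06345.

\bibitem[LW54]{LW} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem[Lan14]{Lan} A. Langer, \emph{Semistable modules over Lie algebroids in positive characteristic}, Doc. Math. \textbf{19} (2014), 509--540.

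\bibitem[Lau96]{Lau} G. Laumon, \emph{Transformation de Fourier g\'en\'eralis\'ee}, arXiv:alg-geom/9603004.

\bibitem[Lun73]{Luna} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973), 81--105.

\bibitem[Lun11]{Lunts} V. Lunts, \emph{Lefschetz fixed point theorems for Fourier--Mukai functors and DG algebras}, arXiv:1102.2884.

\bibitem[Mat05]{Mat} D. Matsushita, \emph{Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer. J. Math. \textbf{127} (2005), 243--259.

\bibitem[Mil68]{Mil} J. Milnor, \emph{Singular points of complex hypersurfaces}, Ann. of Math. Stud. \textbf{61}, Princeton, 1968.

\bibitem[Moc16]{Moc} T. Mochizuki, \emph{Asymptotic behaviour of certain families of harmonic bundles on Riemann surfaces}, J. Topol. \textbf{9} (2016), 1021--1073.

\bibitem[OS25]{OS} G. Oh and K. Shimizu, \emph{Moduli stacks of crystals and isocrystals}, arXiv:2504.14801.

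\bibitem[Ser62]{Ser} J.-P. Serre, \emph{Endomorphismes compl\`etement continus des espaces de Banach $p$-adiques}, Publ. Math. IH\'ES \textbf{12} (1962), 69--85.

\bibitem[Shi15]{Shi} A. Shiho, \emph{Notes on generalizations of local Ogus--Vologodsky correspondence}, J. Math. Sci. Univ. Tokyo \textbf{22} (2015), 793--875.

\bibitem[Sim94]{Sim94} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety II}, Publ. Math. IH\'ES \textbf{80} (1994), 5--79.

\bibitem[Sim97]{Sim97} C. Simpson, \emph{The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. \textbf{62}, Part 2 (1997), 217--281.

\bibitem[TT90]{TT} R. Thomason and T. Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990, 247--435.

\bibitem[Ver95]{Ver} M. Verbitsky, \emph{Tri-analytic subvarieties of hyperkaehler manifolds}, Geom. Funct. Anal. \textbf{5} (1995), 92--104.

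\bibitem[Voe96]{Voe} V. Voevodsky, \emph{Homology of schemes}, Selecta Math. \textbf{2} (1996), 111--153.

\bibitem[Yu23]{Yu} H. Yu, \emph{Comptage des syst\`emes locaux $\ell$-adiques sur une courbe}, Ann. of Math. \textbf{197} (2023), 423--531.

\end{thebibliography}

\end{document}
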